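# The chromatic index of chordal graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a chordal graph of sufficiently large maximum degree Δ is Δ-edge-colourable unless it is neighbourhood-overfull. This proves a conjecture of de Figueiredo, Meidanis and de Mello for large Δ. It follows that the chromatic index of every chordal graph can be computed in linear time, which settles a problem left open in Johnson's 1985 NP-completeness column.

## 1. Introduction

The chromatic index χ′ of a simple graph of maximum degree Δ is Δ or Δ+1 [15], and deciding which is NP-complete [9]. Its complexity on chordal graphs, and even on interval graphs, was left open by Johnson [10] and is still open in the update [5].

A graph is *neighbourhood-overfull* if Δ is even and some vertex w of degree Δ has more than Δ²/2 edges inside its closed neighbourhood. Such a graph has χ′ = Δ+1. De Figueiredo, Meidanis and de Mello [4] conjectured that this is the only obstruction for chordal graphs.

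**Previous results.** The conjectured characterisation holds for:

- graphs with a universal vertex (Plantholt [14]);
- split graphs with odd Δ (Chen, Fu and Ko [1]);
- dually chordal graphs, including interval graphs, with odd Δ (de Figueiredo, Meidanis and de Mello [3]);
- split-indifference graphs (Ortiz, Maculan and Szwarcfiter [13]);
- split-comparability and split-interval graphs (Gonzaga et al. [7]).

Recently Chen, Folz and Shan [2] proved the Overfull Conjecture for large graphs. Their theorem determines χ′ for large graphs with at most about 4Δ vertices. Chordal graphs can have arbitrarily many vertices for a given Δ.

**New results.**

**Theorem 1.** *There is Δ₀ such that a chordal graph of maximum degree Δ ≥ Δ₀ has χ′ = Δ+1 if and only if it is neighbourhood-overfull.*

**Corollary 2.** *The chromatic index of an arbitrary chordal graph can be computed in linear time. In particular, this holds for interval, proper interval, strongly chordal and split graphs.*

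*Proof.* If Δ < Δ₀, the line graph has bounded treewidth, and standard dynamic programming applies. Otherwise compute a perfect elimination ordering, and let U(x) be the clique of later neighbours of x. The number of triangles at w is

$$\binom{|U(w)|}{2}+\sum_{x:\,w\in U(x)}(|U(x)|-1).$$

These numbers take linear time to compute, and they determine whether the graph is neighbourhood-overfull. ∎

We do not compute Δ₀, and the structural conjecture remains open for Δ < Δ₀.

**Method.** The key idea comes from the kernelization of Grüttemeier, Komusiewicz and Morawietz [8]. They separate a core from a low-degree periphery, and show that a region is irrelevant by moving an uncoloured edge along a path to a place with a spare colour.

We apply this idea at the leaves of a chordal graph, and let the periphery grow during an induction. Moving the uncoloured edge eliminates every leaf region except those containing a clique of order close to Δ (Section 3). As in [2], such a clique imposes only a parity condition on each colour. We encode that condition in a new piece of periphery (Sections 4–6).

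## 2. Setup

Throughout, Δ is sufficiently large, colours come from [Δ], and

$$h=\lfloor\Delta/2\rfloor,\qquad g=\lceil\Delta/2\rceil .$$

### Quoted results

**Theorem A.** *There is ε₀ > 0 such that the following holds for large Δ. Let K be a complete graph with (1−ε₀)Δ ≤ |K| ≤ Δ+1. Give each vertex a list of |K|−1 colours from [Δ]. Suppose each colour lies in an even number of lists and is absent from at most ε₀Δ lists. Then K has a proper edge-colouring in which each vertex sees exactly the colours of its list.*

This is the complete-graph case of [2, Theorem 2.3]. It also follows from Keevash's theorem [11, Theorem 3.2], applied to triangles consisting of two vertices and a colour.

**Lemma B** (cf. Nash-Williams [12]). *Given two laminar families on a finite set and an integer p ≥ 1, the set can be partitioned into p classes so that each member J of either family meets each class in ⌊|J|/p⌋ or ⌈|J|/p⌉ elements.*

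We call such a partition *equitable* on these sets. It is obtained by repeatedly rounding a constant vector, using total unimodularity.

We also use standard facts about chordal graphs [6].

- Gluing two chordal graphs along a clique gives a chordal graph.
- There is a simplicial vertex outside any clique that is not the whole vertex set.
- There is an *elimination forest*: a rooted forest on the vertex set in which every edge of the graph joins an ancestor to a descendant, with the following property. Let T(x) be the subtree rooted at x, and U(x) the set of ancestors adjacent to x. Then U(x) is a clique containing every neighbour of T(x) outside T(x). In particular, an ancestor adjacent to x is adjacent to all vertices between itself and x.

### The induction

A *host* is a chordal graph of maximum degree at most Δ in which, if Δ is even, no vertex of degree Δ has more than Δ²/2 edges inside its closed neighbourhood. Chordal subgraphs of hosts are hosts.

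An *instance* consists of a host G, a spanning subgraph H, and a partition of V(G) into a set F of *full* vertices and some *groups* of *soft* vertices. We require:

- **(I1)** H[F] = G[F]. Each group is a clique in G, is independent in H, and meets at most 2h edges of H.
- **(I2)** Each soft vertex has H-degree at most h. It has at most h full G-neighbours, and at most h−1 if its group is not a singleton.

A partial edge-colouring of H is *valid* if it is proper and every group meeting d coloured edges sees at least min(d,h) colours.

We prove that **every instance has a valid colouring of all of H**. Taking H = G and F = V(G) gives Theorem 1. Fix a counterexample that minimises |F|, and then |E(H)|.

Suppose an edge at a soft vertex y, in group Y, is uncoloured. If Y meets fewer than h coloured edges, the colours *allowed* at y are those absent from Y. Otherwise they are those missing at y. At most h−1 colours are not allowed.

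Giving an edge a colour that is allowed at its soft ends and missing at its full ends preserves validity. By minimality, H therefore has no edge between soft vertices. Hence F ≠ ∅.

To *pad* a full vertex is to raise its degree to Δ by adding pendant edges, each ending in a new singleton group. Padding does not affect colourability.

### Chains

Partition the vertices into *blocks*, each a group or a single vertex, and fix two colours c,d. In each block, link ends of c-edges to ends of d-edges in pairs. First link those at a common vertex, and then link as many others as possible. The links arrange the edges into open and closed alternating *(c,d)-chains*. To *flip* a chain is to exchange its two colours.

- **(K1)** Flipping any set of (c,d)-chains keeps the colouring proper. The number of colours seen by a block does not decrease. The number seen by any group decreases by at most one.
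- **(K2)** If d is absent from a block, every c-edge at that block ends a chain there.

For (K1), note that a block seeing both colours contains a link, and so continues to see both.

**Lemma 3.** *Let xy ∈ E(H), with x full and y soft. In every valid colouring of H−xy, every colour allowed at y appears on an edge from x to a full vertex. Moreover, G[F] has minimum degree at least h+1.*

*Proof.* This is a version of Vizing's fan argument. Let α be missing at x and let β be allowed at y. Since H is not colourable, α is not allowed at y and β is present at x. Suppose that the β-edge is xy′ with y′ soft.

Take as blocks the groups seeing at most h colours, and all other vertices individually. For soft z, let L(z) be the set of colours absent from its block. Then |L(z)| ≥ g.

All colours of L(y) are allowed at y, so α ∉ L(y). Also α ∉ L(y′), since otherwise we could give xy′ colour α and xy colour β. Thus there is γ ∈ L(y) ∩ L(y′), and γ ≠ α,β.

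For each z ∈ {y,y′}, choose the end of an α-edge in its block, at z if possible. The two ends are distinct. Indeed, if y and y′ share a group, that group sees the allowed colour β, so it meets at least h coloured edges. Then α is present at y. It is also present at y′, since otherwise the recolouring above works.

By (K2), both chosen ends are ends of (α,γ)-chains. A chain through x also ends at x. So for some z ∈ {y,y′} the chosen chain avoids x. Flip it; the colouring stays valid by (K1).

Now α is missing at z, and the group of z sees γ. If the group still sees α, it sees more than h colours. Either way α ∈ L(z), with L computed for the new colouring. We showed above that this is impossible.

Hence a full vertex with a soft H-neighbour has at least Δ−h+1 ≥ h+1 full neighbours. A full vertex with no soft H-neighbour and at most h full neighbours could be made a singleton group, contrary to minimality. ∎

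## 3. Moving the uncoloured edge

**Lemma 4.** *Fix 0 < ε ≤ 1/100 and put η = ε/1000. Let U be a clique of G, let V₀ be a union of components of G−U, and put W = V₀ ∩ F. If ηΔ ≤ |W| ≤ 3ηΔ, then |U ∩ F| > (1−ε)Δ.*

*Proof.* Suppose that S = U ∩ F has at most (1−ε)Δ vertices. By Lemma 3, each vertex of W has at least (1/2−3η)Δ neighbours in S. Implicit constants below depend only on ε.

We first choose v ∈ W and an edge e₀ at v such that H−e₀ has a valid colouring.

*Case I: some v ∈ W has a soft H-neighbour y₀.* Take e₀ = vy₀.

*Case II: there is no such vertex.* Delete from G all edges between W and V₀∖W. The result is a host containing H, because it is G[U∪W] and G−W glued along U. It has a simplicial vertex v ∈ W.

Every vertex of W shares at least εΔ/2 neighbours in S with v. So the set B of vertices of N(v) ∩ S with at least ε|W|/4 neighbours in W has size at least εΔ/4. Choose a₀ ∈ B and put e₀ = va₀. Deleting e₀ from the new host preserves chordality, so minimality applies to H−e₀.

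In both cases, pad the vertices of W−v. Each now has at least εΔ/2 *soft edges*, meaning edges to soft vertices. A *near-colouring* is a valid colouring of all but one edge of the padded graph.

Fix a near-colouring with e₀ uncoloured. For the rest of the proof, the blocks are the groups that see at most h+ηΔ colours in it, and all other vertices individually. Every colouring below differs from this one in fewer than ηΔ colour classes. Consequently, all flips preserve validity, and every soft block always misses at least 0.49Δ colours.

Let e = bw be a coloured edge with b ∈ S and w ∈ W−v. A soft edge f at w is an *exit* for e if the colour of e is absent from the block containing the soft end of f. Call e *flexible* if it has at least ρΔ exits, where ρ > 0 is a small constant fixed in Claim 2. Call e *c-ready* if it has an exit of colour c.

The exits of e depend only on its colour class. If e has colour d and is c-ready, then by (K2) its (c,d)-chain ends with e followed by that exit.

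**Claim 1.** *Take a near-colouring, a colour c, O(1) protected full vertices and O(1) forbidden colours. Let E be a set of Ω(Δ) flexible edges whose ends in S are protected. There are non-forbidden colours γ,γ′ such that flipping some (c,γ)-chains and then some (c,γ′)-chains makes at least ρ|E|/5 edges of E c-ready. These edges have colours outside {c,γ,γ′}, and no edge at a protected vertex changes.*

*Proof.* There are at least ρΔ|E| pairs (e,f) with e ∈ E and f an exit for e. Each f lies in O(1) pairs. Some non-forbidden γ ≠ c is absent from the block of f for at least a 0.48 fraction of the pairs.

Flip all (c,γ)-chains that end in a soft block missing γ, except those through protected vertices. By (K2), c is now absent from all but O(1) of these blocks. A block meets at most Δ edges. So c is absent from the block of f for at least ρΔ|E|/3 pairs.

Among those pairs, at least ρ|E|/4 have f of the same non-forbidden colour γ′. Their edges e are distinct. Flip the (c,γ′)-chains ending with these edges f, again excepting chains through protected vertices. The exceptions lose O(1) pairs. Discard a further O(1) pairs in which e has colour c, γ or γ′. ∎

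We call this operation *preparing c for E*.

**Claim 2.** *For sufficiently small ρ, there are a near-colouring φ with e₀ uncoloured, a colour α missing at v, a colour β₀ ≠ α, and disjoint sets A ⊆ N(v) and B ⊆ S of size Ω(Δ), with the following properties.*

1. *A ∪ B is a clique of full vertices, and each b ∈ B meets at least 2ρΔ flexible edges.*
2. *For each a ∈ A, put βₐ = φ(va). There is a move that colours e₀, uncolours va, and leaves βₐ missing at a. It changes only the classes β₀ and βₐ. It remains available, and preserves validity, after flips on other colours.*

*Proof.* In Case II, all soft edges at W are padding edges, so all coloured edges between S and W−v are flexible. Choose α missing at v and β₀ missing at a₀. They differ, since e₀ cannot be coloured. Prepare β₀ for the edges from a₀ to W−v, protecting a₀ and v.

Let a₀w be β₀-ready, with colour β. Exchanging its colour with that of its exit makes β missing at a₀. So v must have a β-edge va, and we can pass β from va to e₀. Let A consist of these vertices a. Shrink A and B to make them disjoint.

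In Case I, we first produce many exits. Choose ⌊ηΔ/4⌋ disjoint pairs of colours uniformly at random, and flip each of their chains independently with probability 1/2. Fix w ∈ W−v. We show that the expected number of pairs (bw,f), with f an exit for bw, is then Ω(Δ²).

Suppose first that some soft block receives μ ≥ εΔ/40 edges from w. Initially, at least (1/2−η)Δ colours are absent from this block, and at least (1/2−3η)Δ colours lie on edges from w to S. Both sets avoid the colours of those μ edges. So they share at least μ−4ηΔ ≥ 21ηΔ colours, of which at most ηΔ/2 are disturbed. This gives Ω(Δ²) pairs.

Otherwise, let w have σ soft edges and n edges to S. Each soft block receives at most σ/20 of them. Consider triples (e,f,γ), where e joins w to S, f is a soft edge at w, and γ is absent from the block of f. There are at least 0.49nσΔ triples. Writing c for the colour of e, discard those in which:

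- γ = c, which removes at most nσ triples;
- c occurs more than 20 times at the block of f, which removes at most (Δ/20)σΔ ≤ 0.11nσΔ;
- the (c,γ)-chain through e ends in that block, which removes at most nΔ·2σ/20.

There remain Ω(Δ³) triples. For each, the pair {c,γ} is chosen with probability Ω(1/Δ). Given this, with probability at least 2⁻²¹ the chain through e is flipped and no (c,γ)-chain meeting the block is flipped. Then f is an exit for e. For fixed (e,f), these events are disjoint for different γ. This proves the estimate.

Some outcome φ therefore has Ω(Δ³) edge–exit pairs. Averaging gives ρ and B. By Lemma 3, Ω(Δ) edges va with a ∈ S have colours allowed at y₀. Their ends form A, and the move passes the colour from va to e₀. Choose α missing at v and any β₀ ≠ α, and again shrink A and B. ∎

Call an edge ab, with a ∈ A and b ∈ B, *reachable* if flips involving at most seven colours, none of them β₀ or βₐ, turn φ into a colouring in which the colour of ab is missing at v.

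**Claim 3.** *All but O(Δ) edges between A and B are reachable.*

*Proof.* Let c ∉ {α,β₀}. It suffices to find a reachable edge among any ⌈100/ρ³⌉ edges aᵢbᵢ of colour c. Protect v and all aᵢ,bᵢ. Forbid α, c, β₀ and all φ(vaᵢ). Note that no φ(vaᵢ) equals α or c.

Prepare c for the flexible edges at the bᵢ. Then prepare α for the resulting c-ready edges. At least 4Δ edges are now both c-ready and α-ready. Four of them have a common non-forbidden colour d.

Flip the (α,d)-chain starting at v, if there is one, so that d is missing at v. This chain has only one other end. Hence it contains at most one of the four edges, and it brings at most one d-edge into soft blocks that previously missed d.

Thus at least two of the four edges still have colour d and are followed by a soft c-edge that ends their (c,d)-chain. A (c,d)-chain through v ends at v, so one of these chains avoids v. It contains the corresponding edge aᵢbᵢ. Flip it. Now aᵢbᵢ has colour d.

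The colours used were α, c, d and four preparation colours. ∎

Put m = ⌈1000/ρ⁴⌉. By Claim 3, some a ∈ A meets m reachable edges ab₁,…,abₘ. Put β = βₐ, and let ψ be obtained from φ by the move of Claim 2.

For each i, perform the flips witnessing reachability of abᵢ, make the same move, and pass the colour of abᵢ to va. This gives a near-colouring φᵢ with abᵢ uncoloured. The colourings ψ,φ₁,…,φₘ agree outside O(1) *exceptional* colour classes. The colour β is not exceptional, and it is missing at a.

At each bᵢ, choose ⌈ρΔ⌉ edges that are flexible in ψ and have non-exceptional colours. In ψ, prepare β for all these edges, protecting a and the bᵢ and forbidding the exceptional colours. Make the same flips in every φᵢ. For at least ρm/10 indices i, at least ρ²Δ/10 of the chosen edges at bᵢ are now β-ready. Fix the links in ψ for each pair (β,d).

For each such i, choose cᵢ missing at bᵢ in φᵢ. Necessarily cᵢ ≠ β. In φᵢ, prepare cᵢ for these β-ready edges, protecting a and bᵢ and forbidding β. We obtain at least ρ³Δ/50 edges at bᵢ that are both β-ready and cᵢ-ready. Their colour classes, and the class β, are the same as in ψ. Let Dᵢ be the set of their colours.

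Let e be one of these edges, with colour d, and let f and f′ be its exits of colours β and cᵢ. Let C be the (β,d)-chain through e in ψ. It ends with e,f. We claim that C contains a.

Suppose not. In φᵢ, flip the two-edge chain e,f′, so that d becomes missing at bᵢ. Keep the old links that do not involve e. The (β,d)-chain starting at bᵢ, if any, then consists of the rest of C, possibly followed by f′,f. It avoids a. Flipping it makes β missing at both a and bᵢ, so abᵢ can be coloured, a contradiction.

Thus, for d ∈ Dᵢ, the (β,d)-chain starting at a in ψ has its penultimate edge between bᵢ and W. This determines i, so the sets Dᵢ are disjoint. But their sizes sum to at least mρ⁴Δ/500 > Δ. This contradiction proves Lemma 4. ∎

## 4. An almost complete leaf region

Fix an elimination forest of G. Lemma 4 has the following consequence, for fixed ε ≤ 1/100 and η = ε/1000.

> **(†)** If T(x) has at least εΔ full vertices, there is x′ ∈ T(x) such that C = (U(x′)∪{x′}) ∩ F has more than (1−ε)Δ vertices. Moreover, at least ηΔ full vertices of T(x′) have at least 0.49Δ neighbours in C.

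To see this, take a deepest x′ ∈ T(x) whose subtree has at least ηΔ+1 full vertices. A suitable union of its child subtrees has between ηΔ and 3ηΔ full vertices. Apply Lemmas 3 and 4.

From now on, fix ε = min(10⁻⁷, ε₀/10) and put t = εΔ+1. A *big clique* is a clique of more than (1−ε)Δ full vertices. One exists by Lemma 3 and (†). Each vertex of a big clique K has at most t neighbours outside K. Hence

> **(∗)** at most 3t vertices outside K have at least 0.48Δ neighbours in K.

Choose a big clique K whose ⌈Δ/4⌉-th vertex from the top, called o, is as deep as possible. Let P be the forest path from o to the lowest vertex of K. All vertices of (P∪U(o))∖K are adjacent to o, so there are at most t of them.

**Each subtree of the forest T(o)−P has fewer than Δ/100 full vertices.** Otherwise apply (†) inside it with parameter 1/100, obtaining x′ and C. If C met K, then |C∖K| ≤ t, contradicting (∗) because 10⁻⁵Δ > 3t. So T(x′) has no neighbour in K.

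Apply (†) inside T(x′) with parameter ε. This gives a big clique disjoint from K, with at most t vertices outside the subtree. Its ⌈Δ/4⌉-th vertex is deeper than o, a contradiction.

By Lemma 3, every full vertex of T(o)−P therefore has at least 0.48Δ neighbours in K.

Call a full vertex *central* if it has at least 0.6Δ neighbours in K. The *rank* of a set of full vertices is its number of central vertices, plus one if it contains a non-central vertex.

Let v be the lowest full vertex of P for which U(v) ∩ F has rank at most g−1. The vertex o has this property, and the lowest vertex of K does not. Let x₁,x₂,… be the full vertices of P below v, in order. Define

$$Z=U(v)\cap F,\qquad D=T(v)\cap F,\qquad X=Z\cup D .$$

Let Q be the set of non-central vertices of X. Let M be the set of edges of G[X] with a central end.

Since U(x₁) ∩ F ⊆ Z∪{v}, the ranks of Z and Z∪{v} are g−1 and g. Thus

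$$|Z|=g-1+q,\qquad\text{where } q=\max(0,|Q\cap Z|-1)\le t .$$

Also K ⊆ X. Each vertex of Z ∪ (P∩D) is adjacent to all other vertices of Z∩K, and |Z∩K| ≥ g−1−t. So every vertex of X has at least 0.48Δ neighbours in K, and |X∖K| ≤ 3t.

Pad the vertices of X, obtaining H⁺. A *slot* is an edge of H⁺ with exactly one end in X. We record three facts.

**(S1)** *Each vertex of X has at most h slots, and each vertex of D has at most g−1. Each vertex of Z meets at most h+1 edges outside M.*

For D this is Lemma 3, and for central vertices it is clear. If z ∈ Q∩Z, the ranks show that v is central and that z has g−1 central neighbours in Z∪{v}. It has a further neighbour in X: another vertex of Q∩Z if there is one, and x₁ otherwise.

**(S2)** *Each vertex of Q has at least 0.39Δ slots.*

Indeed, it has at most 0.6Δ+3t neighbours in X.

**(S3)** *If a group has an H-neighbour in D, all its edges go to X.*

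A soft vertex of U(v) is adjacent to the at least h vertices of Z∪{v}. By (I2), it forms a singleton group and has no other full neighbour. Any other group with a neighbour in D is a clique meeting T(v) and avoiding U(v), so it lies inside T(v).

Call the groups in (S3), and the padding groups, *lower*. Slots ending in lower groups are *D-slots* or *Z-slots*, according to their end in X. All other slots are *upper*; they have an end in Z. Let Λ, k and u be the numbers of D-slots, Z-slots and upper slots. Put

$$\kappa=k+u,\qquad s=\Lambda+\kappa\equiv\Delta|X|\pmod 2 .$$

**Lemma 5.**

1. *Λ ≥ 0.99κ. If Λ < 2h, then Λ ≥ κ.*
2. *If Λ < 2.1h, then Q∩D and Q∩Z each have at most two vertices, and no edge joins these sets.*
3. *If s < 2h, then |X| is even, u ≤ s/2, and each vertex of X and each lower group meets at most s/2 slots.*

*Proof.* Put j = |X|−Δ−1 and π = g−h. Let ν be the number of non-edges in D. Counting degrees gives

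$$\Lambda-\kappa=2\nu+|D|(\Delta+1-|D|)-|Z|(\Delta+1-|Z|)=2\nu-j(j+3-2q-\pi). \tag{1}$$

*Part 1.* Suppose j ≥ 0. Every vertex of X has at least j non-neighbours in X, and those of v lie in D. The vertex xᵢ has at least g neighbours in Z∪{v,x₁,…,xᵢ₋₁}. So it has at least j−q−i+1 non-neighbours in D∖{v,x₁,…,xᵢ}. There are more than 3t ≥ j vertices xᵢ. If q ≤ j, it follows that

$$2\nu\ge 2j+(j-q)(j-q+1)\ge j(j+3-2q).$$

If q > j, then 2ν ≥ 2j gives the same bound. Hence Λ ≥ κ.

Suppose j < 0. Then |j| ≤ t, and every vertex of X has at least |j| slots. So (1) gives

$$\Lambda\ge\kappa+2\nu-3t|j|\ge0.99\kappa+2\nu. \tag{2}$$

If Λ < κ, then (1) forces |j| ≥ 3 or q ≥ 1. In the first case κ ≥ 3(g−1). In the second, (S2) gives κ ≥ 0.78Δ+g−2. Either way, (2) gives Λ > Δ.

For the remaining parts we need a bound when j > 0. Put r = |X∖K|. Each vertex of K has at most r−j neighbours outside K. Counting slots at X∖K gives

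$$s\ge r\Delta-|K|(r-j)-r(r-1)=j(\Delta-2r+j+1)\ge j(\Delta-6t). \tag{3}$$

*Part 2.* The size bounds follow from part 1 and (S2). Suppose z ∈ Q∩Z is adjacent to x ∈ Q∩D. Their neighbourhoods in K are nested, since G has no induced 4-cycle. So at least 0.39Δ vertices of K are adjacent to neither. These lie in D, whence ν ≥ 0.39Δ. Also κ ≥ 0.39Δ.

Since s < 2.2Δ, (3) gives j ≤ 2. Now (1) or (2) gives Λ ≥ 1.16Δ, a contradiction.

*Part 3.* Let N be the number of non-edges in X, so that s = 2N−j|X|. If j < 0, then s ≥ |j||X| ≥ Δ. If j ≥ 2, then s ≥ Δ by (3).

If j = 1, the complement of G[X] has no isolated vertex. It is then connected, since G has no induced 4-cycle. So N ≥ |X|−1, and again s ≥ Δ.

Thus j = 0 and N = s/2 < h. Some vertex has no slot, so its closed neighbourhood is X. Moreover G[X] has more than Δ²/2 edges. As G is a host, Δ is odd and |X| is even.

The number of slots at a vertex now equals its number of non-neighbours in X. So any clique of G[X] meets at most N slots. It remains to show that the H-neighbours of a lower group form a clique.

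Two non-adjacent such neighbours would have at least Δ−N > h common neighbours in X. Take a shortest G-path between them with interior in the group. By chordality, each common neighbour is adjacent to every interior vertex of the path. This contradicts (I2). ∎

## 5. Arranging the parities

Call a colour *right* if the number of slots with that colour is congruent to |X| modulo 2, and *wrong* otherwise. When all slots are coloured, the number of wrong colours is even, since s ≡ Δ|X|.

**Lemma 6.** *Suppose a valid partial colouring colours all slots. Designate h base colours and g−r other, fresh, colours, and suppose the remaining r colours are right. Declare some slots free, so that:*

- *every free slot has a base colour and ends in a group whose edges are all slots;*
- *each base colour has at least two free slots;*
- *no fresh colour occurs at the X-end, or in the group, of a free slot.*

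*Assume either r = 0, or r ≤ h/100 and at least h/20 base colours have three or more free slots. Then the free slots can be validly recoloured so that every colour is right.*

*Proof.* Two free slots of different colours *conflict* if they share their X-end, share their soft end, or lie in the same group with each being the only slot of its colour there. A slot conflicts with at most two slots of any other colour: one through its X-end and one through its group.

We use four moves. Different moves use disjoint sets of colours, so they do not interfere.

**(a)** Recolour one free slot from a wrong base colour to a wrong fresh colour.

**(b)** Recolour two free slots of a right base colour with two different wrong fresh colours.

**(c)** Correct two wrong base colours c,c′ using a right fresh colour d. If they have non-conflicting free slots, give these two slots colour d. Otherwise take free slots f,f′ of colour c and e of colour c′. Give f,f′ colour d and give e colour c. This is proper, because e conflicts with one of f,f′ through its X-end and with the other through its group.

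**(d)** Take pairwise non-conflicting free slots of three wrong base colours, and give all three the same wrong fresh colour.

No move decreases the number of colours at a group. In the second version of (c), the group of e sees both c and d afterwards. Every other affected group gains a fresh colour and loses at most one base colour.

The slots required in (d) exist among any sufficiently large constant number of base colours having three free slots. Label three slots of each colour 1,2,3. By Ramsey's theorem, there are colours c₁<c₂<c₃ whose three pairs have the same pattern of conflicts, including their types.

Suppose slot p of c₁ conflicts with slot p′ of c₂. Then slot p′ of c₃ has that type of conflict with slot p of both c₁ and c₂. Each type of relation is transitive, so slots p and p′ of c₂ are related in the same way. This forces p = p′. So we may take slot i of cᵢ for i = 1,2,3.

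Let a and b count the wrong base and wrong fresh colours, so a ≡ b (mod 2). Let n count the unused fresh colours.

If a ≤ b, use (a) a times and (b) a further (b−a)/2 times. This needs (a+b)/2 ≤ h base colours.

If a > b, use (a) b times and (c) a further (a−b)/2 times. This needs (a+b)/2 ≤ n, which holds when r = 0.

For r > 0, first apply (d) while a > b and (a+b)/2 > n. Each application reduces (a+b)/2−n by one and preserves a ≥ b, so at most r are needed. At each application, a > n ≥ h−2r and b > 2n−h > 0. In particular, at least h/20−2r wrong base colours have three free slots. So (d) is available. ∎

**Lemma 7.** *H⁺−M has a valid colouring in which every colour is right.*

*Proof.* We must colour the edges not meeting X, the slots, and the edges of G[Q].

Delete D from the instance, and delete from H all edges at lower groups. By minimality, the resulting instance has a valid colouring. This colours the edges not meeting X, the upper slots, and the edges inside Z.

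If Λ < 2h, we can also ensure that

$$\text{the upper slots carry at least }\min(u,h)\text{ colours.} \tag{4}$$

This is automatic if some vertex has h upper slots. Otherwise, before applying minimality, delete from H the edges inside Z and make Z a group. Conditions (I1) and (I2) hold: we have u ≤ Λ < 2h by Lemma 5, and each remaining full neighbour of a vertex of Z is joined to it by an upper slot.

If Λ ≥ 2h, erase the colours inside Z except on G[Q∩Z]. If Λ < 2h, erase all colours inside Z.

Every partition below is equitable on the slots at each vertex of X (the first laminar family), and on the slots at each soft vertex and each group (the second). Only slots being partitioned are counted. With h classes, giving the classes distinct colours colours these slots validly, by (S1) and (I2).

### Case 1: Λ ≥ 2h

For z ∈ Z, let b(z) count its coloured edges and k(z) its Z-slots. Give each Z-slot at z *weight* b(z).

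By (S1), b(z)+k(z) ≤ h+1, so weights are at most h. By (S2), Σ(b(z)+k(z)) ≤ 1.001κ. The total weight is therefore

$$\sum_z b(z)k(z)\le\frac{h+1}{4}\cdot1.001\kappa\le0.26h\Lambda .$$

**Selecting groups.** Order the groups that have D-slots by increasing ratio of weight to number of D-slots. Select groups in this order until they have at least 2.1h D-slots, or until all are selected. Call their slots *selected*.

The selected weight is at most 0.97h². Indeed, if the last group has at most 1.6h D-slots, it is at most 0.26·3.7h². Otherwise that group has at most 0.4h Z-slots, and the selected weight is at most 0.26·2.1h²+0.4h².

**Partitioning.** Add dummy elements of weight zero to the selected Z-slots to form a set J₀ of size divisible by h. Partition J₀ together with all D-slots into h classes.

For this partition, add to the first laminar family the set J₀ and, for 1 ≤ τ ≤ h, its subset of elements of weight at least τ. Add to the second family the set of all selected slots and dummies.

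Since J₀ is divided exactly, the selected D-slots are divided equitably. Every class has at least two. If Λ ≥ 2.1h, at least 0.1h classes have three or more. Summing over τ shows that the weights of any two classes differ by at most h. Discard the dummies.

**Base colours.** Put r = 0 if Λ < 2.1h, and r = ⌈100t⌉ otherwise. Choose a set R of r colours such that at least 0.48r of them are missing at each vertex of Q∩Z. A random set works, by (S1) and Chernoff's bound.

Give the classes distinct base colours outside R, each missing at the Z-ends of the slots in its class. A class of weight ω has at least 2h−r−ω choices. If Hall's condition failed for p classes, each of them would have weight greater than 2h−r−p. Every other class would have weight greater than h−r−p. The total would exceed

$$p(2h-r-p)+(h-p)(h-r-p)=h^2-rh>0.97h^2,$$

which is impossible.

**Edges of G[Q].** Suppose r > 0. Associate with each d ∈ R its own class having three selected D-slots, and choose one of those three, f(d), independently at random.

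Let e be an edge of G[Q] with an end in D. Call d *suitable* for e if d is missing at both ends of e and f(d) does not meet e. The expected number of suitable colours is at least 0.16r. By Chernoff's bound, we may assume that every such e has at least r/10 suitable colours. Since e meets at most 6t < r/10 other edges of G[Q], we can greedily give all these edges suitable colours.

**Finishing.** Colour the remaining Z-slots greedily. At most h colours are present at the end in Z, and at most h−1 are not allowed at the soft end.

For each wrong d ∈ R, recolour f(d) with d. This is valid and makes every colour of R right.

Declare free the selected D-slots that still have base colours. The g−r colours that are neither base colours nor in R are absent from D and from the selected groups. Lemma 6 now makes all colours right.

If r = 0, Lemma 5(2) shows that at most one edge of G[Q] remains, and it lies inside D. Its ends see at most 2(g−1) < Δ colours, so it can be coloured.

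In the two remaining cases, κ ≤ Λ < Δ. By Lemma 5(2), G[Q] has at most one edge inside D, at most one inside Z, and no others. These can be coloured last, so it suffices to colour the slots.

### Case 2: Λ < 2h and u ≤ h

By (4), the upper slots have distinct colours. Any other assignment of distinct colours to them can be obtained by permuting the existing colouring. We may therefore regard the upper slots as ending at distinct vertices of one new group, and colour all slots afresh.

If s ≥ 2h, partition the slots into h classes, each of size at least two, and give the classes distinct base colours. Apply Lemma 6 with r = 0 and all slots free.

If s < 2h, then Lemma 5(3) and Lemma B partition the slots into s/2 pairs, each meeting every vertex and group at most once. Give the pairs distinct colours. Every colour is right because |X| is even.

### Case 3: Λ < 2h and u > h

Here h < u ≤ Λ−k, so k < h. Partition the D-slots and Z-slots into h classes, equitably also on each of these two sets. Every class has one or two D-slots and at most one Z-slot. Exactly 2h−Λ classes have one D-slot.

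The *target* of a colour is the parity of the number of further slots it needs in order to be right. By (4), at least 2h−u colours occur exactly once on upper slots. At least 2h−u colours are unused on upper slots.

We assign disjoint ordered pairs of colours to the classes. Each class of odd size receives an unused colour followed by a once-used colour. Each class consisting of one D-slot and one Z-slot receives two unused colours. This requires 2h−Λ+k ≤ 2h−u unused colours, and no more once-used colours, so it is possible.

In each assigned pair, the targets sum to the size of the class modulo 2. All targets together sum to Δ|X|+u ≡ Λ+k. The remaining classes each consist of two D-slots, so an even number of the remaining colours have target 1. Give these classes pairs of colours with equal targets. When Δ is odd, one colour of target 0 is left over.

Colour each class with its first colour. If its second colour has target 1, give that colour to one of its D-slots instead. Every Z-slot receives a colour unused on upper slots, so the colouring is valid. Every colour is right. ∎

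## 6. Completing the colouring

Among the colourings given by Lemma 7, choose one minimising Σ n(c)², where n(c) counts the slots of colour c at K.

Suppose n(c) ≥ n(d)+5. Form (c,d)-chains, taking the groups and the individual full vertices as blocks. Each chain contributes at most two to n(c)−n(d), so at least three contribute positively. Among these, either one contains an even number of slots, or two contain odd numbers of slots.

Flip that chain or those two chains. The colouring stays valid and all colours stay right. Between one and four units pass from n(c) to n(d), contradicting minimality. Since Σ n(c) ≤ (Δ+1)t, we conclude that n(c) ≤ 2t for every colour c.

Now colour the edges of M inside X∖K greedily. A central end has at most 0.4Δ edges not going to K, and the other end has at most 0.52Δ.

Next process the at most 3t vertices x ∈ X∖K in turn. The number of colours missing at x equals its number of neighbours in K, which is at least 0.48Δ. Throughout, each vertex of K sees at most t colours, and each colour is present at no more than 5t vertices of K. Hall's theorem therefore matches the colours missing at x to its neighbours in K, with each colour missing at its assigned neighbour. Colour these edges accordingly.

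Only the edges inside K remain. Each vertex of K misses exactly |K|−1 colours, and the vertices of X∖K miss none.

Each colour covers an even number of vertices of X through edges inside X. Being right, it covers a number congruent to |X| through slots. So it is missing at an even number of vertices of K, and it is present at no more than 5t ≤ ε₀Δ of them.

Theorem A completes a valid colouring of H⁺, and hence of H. This contradicts the choice of the instance and proves Theorem 1. ∎
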